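\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\title{The Optimal Constant for Convex Hulls in the Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\qed{\hfill $\Box$ \bigskip}
\def\RR{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\eps{\epsilon}
\def\Id{\mathrm{Id}}
\def\tr{\mathrm{tr}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\maketitle

\begin{abstract}
Let $C_n$ be the least constant such that every hyperbolic $n$-polytope with $N$ vertices has volume at most $C_nN$. We prove that
$$
C_n=(e+o(1))\,\frac{\omega_{n-1}}{n^2},
$$
where $\omega_d$ is the volume of the Euclidean unit ball in $\RR^d$. It follows that a covering of $\RR^d$ by equal balls has density at least $(e^{-1/2}-o(1))d$.
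\end{abstract}

\section{Introduction}
This paper determines how much volume a vertex can contribute to a hyperbolic polytope of high dimension. Let $C_n$ be the least constant such that
$$
Vol(conv(x_1,\dots,x_N))\le C_nN
$$
for all $N$ and all $x_1,\dots,x_N\in\HH^n$. Benjamini and Eldan \cite{BE} proved that $C_n$ is finite, and the published version of their paper gives
$$
C_n\le \frac{2(2\sqrt\pi)^n}{\Gamma(n/2)}=2^nn\,\omega_n .
$$
One has $C_2=\pi$, and $C_3$ is twice the volume of the regular ideal tetrahedron (see \cite{STT} and \cite[Theorem 3]{AO}). Lower bounds come from random polytopes. Kabluchko and Schange \cite{KS} computed the mean volume of the hull of $N$ random ideal points. Abrosimov and Ogarko \cite{AO} showed that it is asymptotically linear in $N$, with a coefficient which also appears in the work of Besau, Gusakova and Th\"ale \cite{BGT}.

Our main result lowers the bound of \cite{BE} by a factor of order $2^nn^{5/2}$, and is optimal up to a factor $1+o(1)$.

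\begin{theorem}\label{main}
As $n\to\infty$,
$$
C_n=(e+o(1))\,\frac{\omega_{n-1}}{n^2}.
$$
\end{theorem}

\begin{remark}
The lower bound is an estimate of the coefficient just mentioned. Thus random ideal polytopes have asymptotically maximal volume, when $N\to\infty$ and then $n\to\infty$. In dimension $3$ they reach about $77\%$ of the maximum \cite{AO}.
\end{remark}

Our proof gives no rate for the $o(1)$ in the upper bound. At the price of a factor $e$, there is an explicit estimate with a short proof.

\begin{theorem}\label{explicit}
For $d=n-1\ge5$,
$$
\exp\Big(\frac{d^2}{(d+1)(d+2)}\Big)\frac{\omega_d}{d^2}\le C_n\le\frac{e^2(d+2)^3\,\omega_d}{(d+1)^2(d-2)^2(d-4)} .
$$
\end{theorem}

The passage from $e^2$ to $e$ has a Euclidean application.

\begin{theorem}\label{cover}
Every covering of $\RR^d$ by unit balls has density at least $(e^{-1/2}-o(1))d$.
\end{theorem}

\begin{remark}
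The best earlier bound we know of is $(e^{-3/2}+o(1))d$, due to Coxeter, Few and Rogers \cite{CFR}; see \cite{BGLPS} for a recent account. It is exactly what our argument yields from theorem \ref{explicit}.
\end{remark}

Theorem \ref{explicit} is proved in section 2. As in \cite{BE}, we distribute the volume among cones at the vertices, and as in \cite{CFR}, we compare each simplex with its solid angles. Section 3 reduces theorem \ref{main} to a Gaussian inequality, which is proved in sections 4 and 5. That inequality concerns a linear program whose analogue with independent random constraints belongs to the theory of the spherical perceptron \cite{G,MZZ}. Our proof is guided by the cavity method of that theory (see \cite{Ta}). Here the constraints are arbitrary. In place of removing one independent constraint, we move the Gaussian point away from it.

We work in the half-space model $\RR^d\times(0,\infty)$, where $d=n-1$, with volume form $t^{-d-1}dx\,dt$. We write $\omega=\omega_d$, and $|E|$ for Lebesgue measure. Allowing ideal vertices does not change $C_n$, by monotone convergence. Pushing the vertices to infinity along rays from an interior point enlarges a polytope. So it suffices to consider vertex sets $S\cup\{\infty\}$, where $S\subset\RR^d$ has at most $N$ points. For $x\in conv(S)$ define $h(x)\ge0$ by
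$$
h(x)^2=\min\Big\{\sum_{y\in S}\lambda_y|y-x|^2:\ \lambda_y\ge0,\ \sum\lambda_y=1,\ \sum\lambda_yy=x\Big\}.
$$
Fix a Delaunay triangulation of $S$. The minimum is attained by the barycentric coordinates $\lambda_y(x)$ of $x$ in its simplex. The map $(x,t)\mapsto(x,|x|^2+t^2)$ sends geodesics to straight lines, so the hyperbolic hull is $\{(x,t):t\ge h(x)\}$. Hence
\begin{equation}\label{vol}
Vol(conv(S\cup\{\infty\}))=\frac{\mu(\RR^d)}{d},\qquad d\mu=1_{conv(S)}\,h^{-d}dx .
\end{equation}
We write ``w.h.p.'' for ``with probability tending to $1$ as $d\to\infty$''.

\section{The volume per vertex is of order $\omega_{n-1}/n^2$}
We begin with the upper bound in theorem \ref{explicit}, together with two estimates needed later. Put $\alpha_y(x)=|x-y|^2/h(x)^2$.

\begin{lemma}\label{rays}
For $d\ge5$,

(i) $\mu(\RR^d)\le d\omega N\cdot\dfrac{e^2(d+2)^3}{(d+1)^2(d-2)^2(d-4)}$;

(ii) $\int\sum_y\lambda_y^2\,d\mu\le\frac4d\,\mu(\RR^d)$;

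(iii) $\mu\{x:\alpha_y(x)\le1/4\text{ for some vertex $y$ of the simplex of }x\}\le2^{1-d}\omega N$.
\end{lemma}
\textbf{Proof:} Let $k=d/2$. Let $y$ be a vertex of a simplex, $q$ a point in the opposite facet, and $x=ty+(1-t)q$. Then $\lambda_y(x)=t$ and $h(x)^2=t(1-t)|q-y|^2+(1-t)h(q)^2$. Thus $\alpha=\alpha_y(x)=(1-t)/(t+b)$, where $b=h(q)^2/|q-y|^2$. In polar coordinates at $y$, the measure $\mu$ is solid angle times
\begin{equation}\label{polar}
\alpha^k\frac{dt}{1-t}=\frac{(1-t)^{k-1}}{(t+b)^k}\,dt=\frac{\alpha^{k-1}}{1+\alpha}\,|d\alpha| .
\end{equation}
The solid angles at $y$ add up to at most $d\omega$. Integrating over $\alpha\le1/4$ gives (iii). The measure (\ref{polar}), multiplied by $t$, has a decreasing density with respect to the Beta$(2,k)$ law. Its normalized mean is therefore at most $2/(k+2)$, which gives (ii).

For (i), let $\alpha_0=1+1/k$. Since $\sum\lambda_y=\sum\lambda_y\alpha_y=1$, we have $\sum_yk\lambda_y(\alpha_0-\alpha_y)=1$. Also $t=(1-b\alpha)/(1+\alpha)$. So $\mu(\RR^d)\le d\omega N\sup_{B>0}F(B)$, where
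$$
F(B)=k\int_0^B\Big(1-\frac\alpha B\Big)(\alpha_0-\alpha)\frac{\alpha^{k-1}}{(1+\alpha)^2}\,d\alpha .
$$
The function $\alpha^2/(1+\alpha)^2$ is increasing, so replacing it by its value $c_0=(k+1)^2/(2k+1)^2$ at $\alpha_0$ increases the integrand. Hence
$$
F(B)\le\frac{kc_0}{k-1}\Big(\frac{\alpha_0B^{k-2}}{k-2}-\frac{B^{k-1}}k\Big)\le\frac{e^2c_0(k+1)}{(k-1)^2(k-2)},
$$
the middle expression being maximal at $B=(k+1)/(k-1)$. \qed

On a simplex with vertices $y_i=c+Ru_i$, $|u_i|=1$, we have $h^2=R^2-|x-c|^2=\sum_{i<j}\lambda_i\lambda_j|y_i-y_j|^2$. The average of $h^2$ over the simplex is therefore
\begin{equation}\label{avg}
R^2\,\frac{(d+1)^2-|\sum u_i|^2}{(d+1)(d+2)} .
\end{equation}

\noindent\textbf{Proof of theorem \ref{explicit}:} Only the lower bound remains. Restrict a Poisson process of intensity $1$ to larger and larger balls. By (\ref{vol}) we get $C_n\ge\EE h(0)^{-d}/d$, where $h$ is defined by the whole process. Write the simplex containing $0$ as above, and let $q=-c/R$. By the Mecke and Blaschke--Petkantschin formulas \cite{SW}, the density of $(R,u,q)$ is proportional to
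$$
R^{d^2+d-1}e^{-\omega R^d}\,|conv(u)|\,1_{q\in conv(u)} .
$$
So $\omega R^d$ has law Gamma$(d+1)$ and is independent of $(u,q)$, and $\EE R^{-d}=\omega/d$. The $u_i$ have joint density proportional to $|conv(u)|^2$. They therefore form the determinantal process on the sphere with kernel $1+d\ip u{u'}$, and
$$
\EE\Big|\sum u_i\Big|^2=d+1-\iint\ip u{u'}(1+d\ip u{u'})^2=d-1,
$$
the integrals being with respect to the uniform probability measure. By (\ref{avg}), $\EE(1-|q|^2)=1-\frac{2d}{(d+1)(d+2)}$. Now apply Jensen's inequality to the second factor of $h(0)^{-d}=R^{-d}(1-|q|^2)^{-d/2}$. \qed

\noindent\textbf{Proof of theorem \ref{cover}, given theorem \ref{main}:} Let $S$ be the set of centers in $B(0,\rho)$. Every open ball of radius greater than $1$ contains a center. Hence $B(0,\rho-3)$ is covered by Delaunay simplices of $S$ of circumradius at most $1$. By (\ref{vol}), (\ref{avg}) and Jensen's inequality,
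$$
dC_{d+1}(\#S+1)\ge\omega(\rho-3)^d\Big(\frac{d+2}{d+1}\Big)^{d/2}.
$$
So the density $\liminf_\rho\#S/\rho^d$ is at least $(\sqrt e-o(1))\,\omega/(dC_{d+1})$. \qed

\section{The optimal constant follows from a Gaussian inequality}
From now on $T=d^{1/10}$, and $p$ is the density of $N(0,T)$. Given finitely many unit vectors $a_i\in\RR^d$ and numbers $\beta_i$, we put
$$
X_i=\ip{a_i}x-\beta_i,\qquad x\sim N(0,T\,\Id).
$$
We call $i$ \emph{regular} if $|\beta_i-T|\le T^{3/4}$. In this section we deduce theorem \ref{main} from the following statement.

\begin{theorem}\label{gauss}
Fix $D,K>0$. Suppose that for infinitely many $d$ there is such a family satisfying:

(a) $\#\{i:\beta_i\le T/2+t\}\le d^{10}e^t$ for all $t\in\RR$;

(b) $\sum_{i\ \mathrm{regular}}p(\beta_i)\le Dd$;

(c) with probability at least $1/2$ there are $w_i\ge0$ with $\sum(w_i+w_i^2)\le Kd$ and
$$
\sum w_i(X_i+\ip{a_i}v)\ge\ip xv-d^{0.9}\qquad\text{for all }|v|\le d^{0.55}.
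$$
Then $D\ge1/e$.
\end{theorem}

Since $\EE e^{G-T/2}=1$ for $G\sim N(0,T)$, condition (a) alone implies
\begin{equation}\label{crude}
\EE\,\#\{i:X_i\ge s\}\le d^{10}e^{-s}\qquad(s\in\RR).
\end{equation}

The deduction has two steps. We first show that a point of $S$ cannot be useful at two very different scales. We then apply theorem \ref{gauss} in small Gaussian windows and integrate. Let $\kappa=d^{-1/4}$, and say that $y\in S$ is \emph{near} $x$ if $|x-y|\le(1+\kappa)h(x)$.

\begin{lemma}\label{scales}
For large $d$ one can discard a set of $\mu$-measure at most $e^{-cd}\omega N$, with $c>0$ universal, so that the following holds. If some $y\in S$ is near two remaining points $x,x'$, then $h(x')\ge\kappa h(x)$.
\end{lemma}
\textbf{Proof:} List $S$ so that each point is as far as possible from its predecessors. Let $\rho(y)$ be this distance, infinite for the first point, and let $S_r=\{\rho\ge r\}$. Every point of $S$ is within $r$ of $S_r$. In a set of diameter $\Delta$, all points of $S$ but one have $\rho\le\Delta$.

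Discard the boundaries of the simplices and the set in lemma \ref{rays}(iii). The \emph{scale} of $x$ is the number $s\in2^{\mathbb Z}$ with $s\le h(x)<2s$. Call $x$ \emph{rich} if $B(x,300s)$ contains at least $M=e^{d/1000}$ points of $S_{s/10}$.

The other points are handled by Maurey's sampling argument \cite{P}. Draw $400$ independent vertices with law $\lambda(x)$. With probability at least $1/2$, all are within $40h(x)$ of $x$ and their average is within $h(x)/10$ of $x$. Replacing them by nearest points of $S_{s/10}$, we see that $x$ is within $2s/5$ of an average of $400$ points of $S_{s/10}\cap B(x,81s)$. These points are not all equal, since every vertex of the simplex is farther than $h(x)/2$ from $x$. So one of them, $y$, has $s/10\le\rho(y)\le162s$. There are at most $11N$ such pairs $(y,s)$. If $x$ is not rich, then $B(y,162s)$ contains fewer than $M$ points of $S_{s/10}$. The points which are not rich thus have measure at most $11NM^{400}(2/5)^d\omega\le11(0.6)^d\omega N$. We discard them.

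Let $H_s$ be a maximal set of rich points of scale $s$ with mutual distances greater than $600s$. The balls $B(z,300s)$, $z\in H_s$, are disjoint, and each contains at least $M-1$ points with $s/10\le\rho\le600s$. So $Z=\bigcup_sH_s$ has at most $13N/(M-1)$ points. We discard every rich $x$ with $dist(x,Z)\le(1+700\kappa)h(x)$.

To estimate the loss, order $Z$ as we ordered $S$. Such an $x$, of scale $s$, is within $(1+701\kappa)h(x)\le3s$ of some $z\in Z_{\kappa s}$, and $z$ is within $603s$ of a point of $H_s$. For each point of $H_s$, all of these $z$ but one have $\kappa s\le\rho(z)\le1206s$. So there are $O(\#Z\log d)$ pairs $(z,s)$. Each accounts for measure at most
$$
\int_{B(z,3s)}\min\big(s^{-d},(1+701\kappa)^d|x-z|^{-d}\big)dx\le Cd\,\omega\, e^{701\kappa d},
$$
and the total is as small as required.

Finally, if $y$ is near two remaining points $x,x'$, then
$$
(1+700\kappa)h(x)<dist(x,Z)\le(1+\kappa)h(x)+602h(x'),
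$$
which gives $h(x')\ge\kappa h(x)$. \qed

\noindent\textbf{Proof of theorem \ref{main}:} Fix $\delta>0$. By lemmas \ref{rays}(ii) and \ref{scales}, there is a compact set $E$ of remaining points on which $\sum\lambda_y^2\le8/(\delta d)$, with $\mu(E)\ge(1-\delta)\mu(\RR^d)-e^{-cd}\omega N$. In view of (\ref{vol}) and theorem \ref{explicit}, it suffices to prove
\begin{equation}\label{goal}
\mu(E)\le(e+o(1))\,\omega N/d .
\end{equation}
All error terms below are uniform in $S$.

\medskip\emph{Choosing the windows.} Let $r$ run over the numbers $e^{j/d^2}$, $j\in\mathbb Z$. Put $E_r=\{x\in E:e^{-1/d^2}r<h(x)\le r\}$, and let $V_r$ be the set of $y\in S$ near some point of $E_r$. By lemma \ref{scales}, $\sum_r\#V_r\le d^3N$. Let $g\sim N(0,T\,\Id)$, $g_r=rg/d$, and
$$
G_r=\{z:\PP(z+g_r\in E_r)\ge e^{-T^2}\}.
$$
For $z\in U=\bigcup G_r$, let $r(z)$ be the least $r$ with $z\in G_r$. We claim that
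\begin{equation}\label{windows}
\mu(E)\le(1+o(1))\int_Ur(z)^{-d}dz+o(\omega N/d).
\end{equation}
Indeed, $\mu(E)=(1+o(1))\int\sum_rr^{-d}\,\PP(z+g_r\in E_r)\,dz$. Every $x\in E_r$ is within $r$ of $V_r$, so w.h.p. $x-g_r$ is within $r(1+T/d)$ of $V_r$. The terms with $z\notin G_r$ therefore contribute at most $o(\mu(E))+e^{T-T^2}d^3\omega N$. The other terms have $r\ge r_0=r(z)$. Those with $r^d>e^{T}r_0^d$ add up to $o(r_0^{-d})$. For the rest, comparing the two Gaussian densities on the event $||g|^2/T-d|\le d^{0.6}$ gives
$$
\PP(z+g_r\in E_r)\le(1+o(1))\PP(z+g_{r_0}\in E_r)+e^{-T}.
$$
As the $E_r$ are disjoint, (\ref{windows}) follows.

For $z\in U$ put $u_y=d\log(|y-z|/r(z))$. Remove from $U$ all $z$ such that $\#\{y\in V_{r(z)}:u_y\le k\}>d^9e^k$ for some integer $|k|\le2d^{0.6}$. By Markov's inequality, for given $r$ and $k$ these $z$ have volume at most $d^{-9}\omega r^d\#V_r$. So (\ref{windows}) remains true.

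\medskip\emph{One window.} Fix $z\in U$, and translate and dilate so that $z=0$ and $r=r(z)=d$. Write $x=g$. By the Gaussian isoperimetric inequality \cite{L},
\begin{equation}\label{close}
\text{w.h.p. there is $\tilde x\in E_r$ with }|x-\tilde x|\le d^{0.2}.
\end{equation}
Also $||x|^2-dT|\le d^{0.7}$ w.h.p. In particular $dist(0,E_r)\le2d^{0.55}$, so every $y$ with $u_y\le d^{0.6}$ belongs to $V_r$. By the last removal, no $y$ has $u_y<-d^{0.6}$. For $y\in S$ define
$$
a_y=\frac y{|y|},\qquad\beta_y=\frac{|y|^2-d^2+dT}{2|y|}=d\sinh\frac{u_y}d+\frac T2e^{-u_y/d}.
$$
We apply theorem \ref{gauss} to the points with $u_y\le d^{0.6}$. For them $\beta_y=u_y+T/2+o(1)$, so (a) holds. For (c), take $w_y=\lambda_y(\tilde x)|y|$. W.h.p., for all $|v|\le d^{0.55}$,
\begin{align*}
\sum_{y\in S}w_y(X_y+\ip{a_y}v)&=\ip{\tilde x}{x+v}-\tfrac12(|\tilde x|^2+h(\tilde x)^2-d^2+dT)\\
&\ge\ip{\tilde x}v+\tfrac12(|x|^2-dT-|x-\tilde x|^2)\ge\ip xv-d^{0.9}.
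\end{align*}
The terms with $u_y>d^{0.6}$ are nonpositive, as $\beta_y>|x|+|v|$, and may be dropped. For the others, $\sum(w_y+w_y^2)\le(2+32/\delta)d$. Theorem \ref{gauss} now gives, uniformly in $S$ and $z\in U$,
\begin{equation}\label{local}
\sum_{y\text{ regular for }z}p(u_y+T/2)\ge(1/e-o(1))\,d .
\end{equation}
Since $|x-y|^2=d^2-2|y|X_y+|x|^2-dT$, (\ref{crude}) also gives, in the original units,
\begin{equation}\label{empty}
dist(z+g_{r(z)},S)\ge r(z)\big(1-C\log d/d\big)\quad\text{w.h.p.}
\end{equation}

\medskip\emph{Adding up.} Let $z_1,z_2\in U$ lie on one ray from $y\in S$, with $y$ regular for both. Put $r_j=r(z_j)$, and suppose $k=r_1/r_2\le1$. By lemma \ref{scales}, $k\ge\kappa/2$. Regularity gives $|z_1-z_2|\le r_2-r_1+2Tr_2/d$. Choose one value of $g$ with $|g|\le2d^{0.55}$ for which (\ref{close}) holds at $z_1$ and (\ref{empty}) holds at $z_2$. For $x_2=z_2+g_{r_2}$,
$$
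dist(x_2,S)^2\le\sum_{y'}\lambda_{y'}(\tilde x)|x_2-y'|^2\le r_1^2+|x_2-\tilde x|^2 .
$$
Dividing by $r_2^2$, and using $k\gg d^{-0.45}$, we get
$$
1-\frac{C\log d}d\le k^2+\big((1-k)(1+2d^{-0.45})+2d^{-0.8}\big)^2\le1-k(1-k)+4d^{-1.6}.
$$
Hence $1-k=O(\log d/d)$. So $d\log r(z)$ varies by only $O(\log d)$ over the points of a ray from $y$ for which $y$ is regular.

Integrate (\ref{local}) over $U$ against $r(z)^{-d}dz$. For the term of $y$ use polar coordinates at $y$, with $t=d\log|z-y|$. Since $e^up(u+T/2)=p(u-T/2)$, this term equals $\omega$ times the average over rays of
$$
\int p\big(t-d\log r(z)-T/2\big)\,1_{\{z\in U,\ y\text{ regular}\}}\,dt .
$$
The argument of $p$ is $O(T^{3/4})$, and in this range a shift by $O(\log d)$ changes $p$ by a factor $1+o(1)$. So the integral is at most $1+o(1)$, and
$$
(1/e-o(1))\,d\int_Ur(z)^{-d}dz\le(1+o(1))\,\omega N .
$$
With (\ref{windows}), this proves (\ref{goal}). \qed

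\section{The Gaussian inequality follows by interpolation}
We now assume (a), (b) and (c), and take limits along the given sequence of dimensions. We prove theorem \ref{gauss} up to one lemma, which occupies the next section. Call a function $\psi$ \emph{admissible} if $0\le\psi(s)\le Ce^{s-c|s|}$ for some $C,c>0$.

\begin{lemma}\label{count}
(i) If $\psi$ is admissible, $b$ is bounded and $G\sim N(0,T+b)$, then
$$
\sum_i\EE\psi(G-b/2-\beta_i)\le\Big(D\int\psi(s)e^{-s}ds+o(1)\Big)d .
$$
For regular $i$ and $|s|\le\log^2d$, the density of $G-b/2-\beta_i$ at $s$ is $(1+o(1))p(\beta_i)e^{-s}$.

(ii) W.h.p. all $i$ with $X_i\ge-\log^2d$ are regular, and any two of them satisfy $\ip{a_i}{a_j}\ge-T^{-1/4}$.
\end{lemma}
\textbf{Proof:} The formula for the density follows by expanding the square in the exponent. By (a), at most $d^{10}e^{G-(T+b)/2-s}$ indices have $G-b/2-\beta_i\ge s$. So arguments of $\psi$ outside $[-\log^2d,\log^2d]$ contribute $o(1)$. If an irregular index has its argument in this interval, then $|G-T|\ge T^{3/4}/2$. The weight $e^{G-(T+b)/2}$ turns the law of $G$ into $N(T+b,T+b)$, so the expected number of such indices is at most $d^{10}e^{\log^2d-\sqrt T/10}=o(1)$. This proves (i) and the first part of (ii).

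If $i,j$ are regular and $\ip{a_i}{a_j}<-T^{-1/4}$, then
$$
\PP(X_i+X_j\ge-2\log^2d)\le\exp\Big(-\frac{(\beta_i+\beta_j-2\log^2d)^2}{4T(1-T^{-1/4})}\Big)\le p(\beta_i)p(\beta_j)e^{-T^{3/4}/2}.
$$
Summing over $i,j$ and using (b) completes the proof. \qed

Fix $\eps,\eta\in(0,1)$. Let $\varphi_0$ vanish on $(-\infty,0]$ and satisfy $\varphi_0''(s)=\eps^{-1}\min(s_+/\eps,1)$. Then $\varphi_0(s)\ge(s-\eps)_+^2/2\eps$, so
\begin{equation}\label{young}
ws\le\varphi_0(s)+\eps(w+w^2)\qquad(w\ge0).
\end{equation}
Let $f(s)=\eta e^{(1+\eta)s}$ for $s\le0$, continued to $s>0$ by its second order Taylor polynomial. Then
$$
f'\le(1+\eta)f,\qquad\int_{-\infty}^0f(s)e^{-s}ds=1,\qquad\int_0^\infty f(s)e^{-s}ds\le7\eta .
$$
For $\theta\ge0$ put $\varphi=\varphi_0+\theta f$, and define
$$
M_\theta(x)=\min_{v\in\RR^d}\Big\{\sum_i\varphi(X_i+\ip{a_i}v)-\ip xv+\frac\eps2|v|^2\Big\}.
$$
Let $v=v(x)$ be the minimizer, $Y_i=X_i+\ip{a_i}v$, and, from now on, $\lambda_i=\varphi'(Y_i)$. The equation for the minimizer and its derivative read
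\begin{equation}\label{kkt}
\sum\lambda_ia_i=x-\eps v,\qquad\nabla v=(1+\eps)R-\Id,
\end{equation}
where $R=(\eps\,\Id+\sum\varphi''(Y_i)a_i\otimes a_i)^{-1}$. In particular $\|\nabla v\|\le1/\eps$. Constants $C$ may depend on $D,K,\eps,\eta,\theta$, but not on other parameters unless indicated. Estimates are asserted for $d$ large in terms of all fixed parameters.

\begin{lemma}\label{apriori}
We have $\EE M_0\ge-(\eps K+o(1))d$. For fixed $\theta$ and any random variables $\xi_i$,
\begin{equation}\label{test}
\EE\sum\lambda_i\xi_i\le Cd+\EE\sum\varphi(X_i+\xi_i).
\end{equation}
Moreover,
\begin{equation}\label{moments}
\EE\Big(|v|^2+\sum\lambda_i^2+\sum\lambda_i|X_i|\Big)\le Cd,\qquad\EE\Big|\sum\lambda_i-d\Big|=o(d).
\end{equation}
\end{lemma}
\textbf{Proof:} Let $l_i$ be the tangent line to $\varphi$ at $Y_i$. By (\ref{kkt}),
\begin{equation}\label{dual}
M_\theta+\frac\eps2|v|^2=\sum l_i(X_i)\le\sum\varphi(X_i).
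\end{equation}
Take $\theta=0$ and $m=\EE M_0$. By (\ref{dual}) and lemma \ref{count}, $m\le Cd$ and $\EE|v|^2\le C(d+|m|)$. The gradient of $M_0-|x|^2/2$ is $-(1+\eps)v$. The Gaussian Poincar\'e inequality then shows that the standard deviation of $M_0$ is $o(d+|m|)$. On the event in (c), by (\ref{young}), the function being minimized is at least $\eps|v|^2/2-\eps Kd-d^{0.9}$ on the ball $|v|\le d^{0.55}$. Its value at $0$ is $o(d^{1.1})$ w.h.p., and then by convexity the minimum is attained in this ball. So $M_0\ge-\eps Kd-d^{0.9}$ with probability at least $1/3$, and Chebyshev's inequality gives the first claim.

For general $\theta$ we have $M_\theta\ge M_0$. So (\ref{dual}) bounds $\EE|v|^2$, and it gives (\ref{test}) because $l_i(X_i)+\lambda_i\xi_i\le\varphi(X_i+\xi_i)$. As $\varphi''\le C$, we have $\varphi(X_i)-l_i(X_i)\ge(\lambda_i-\varphi'(X_i))^2/C$, which bounds $\EE\sum\lambda_i^2$. The choice $\xi_i=\eta|X_i|/4$ bounds $\EE\sum\lambda_i|X_i|$.

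Finally take $\xi_i=k|\ip{a_i}x/T-1|$ with $k$ fixed. Lemma \ref{count}, with $b=\pm2k+k^2/T$, gives $\EE\sum\lambda_i|\ip{a_i}x/T-1|\le Cd/k$. Here $k$ is arbitrary, and $\sum\lambda_i\ip{a_i}x/T=(|x|^2-\eps\ip xv)/T$ equals $d+o(d)$ in $L^1$. \qed

The next lemma says that when $x$ moves in the direction $a_i$, the quantity $Y_i$ typically grows no faster than $X_i$.

\begin{lemma}\label{key}
For fixed $\theta>0$, $\ \EE\sum\lambda_i\ip{a_i}{\nabla v\,a_i}_+=o(d)$.
\end{lemma}

Assuming it for the moment, we compare the two parts of $\varphi$.

\begin{lemma}\label{compare}
For fixed $\theta>0$, $\ \EE\sum\varphi_0'(Y_i)\le(1+\eps)\EE\sum f(Y_i)+o(d)$.
\end{lemma}
\textbf{Proof:} By (\ref{moments}) and lemma \ref{count}, at a cost of $Cd/k+o(d)$ we may restrict the left side to regular $i$ with $|X_i|\le k$ and $\lambda_i\le k$. Disintegrate the $i$-th term along lines parallel to $a_i$, parametrized by $s=X_i$. On a bounded range of $s$, up to a factor $1+o(1)$, both sides become integrals against $e^{-s}ds$ and a measure on pairs (index, line) of total mass at most $Dd$.

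On each line $Y=Y_i$ is increasing and $C$-Lipschitz, with $Y'=(1+\eps)\ip{a_i}{Ra_i}$. Let $\tau$ be its zero. Only lines with $\tau\le k$ contribute to the left side, each at most $ke^k$. Since $\varphi''(Y)\ip{a_i}{Ra_i}\le1$, we have $\varphi_0'(Y(s))\le(1+\eps)(s-\tau)_+$. So a line also contributes at most $(1+\eps)e^{-\tau}$.

Let $k'$ be large in terms of $k$. If $\tau<-k'$, the line contributes at least $\eta e^{k'-1}\ge ke^k$ to $\EE\sum f(Y_i)$. On lines with $-k'\le\tau\le k$, the weight $\lambda_i$ is bounded below on $[-2k',2k']$ by a positive constant depending on $k'$. So for fixed $\delta>0$, lemma \ref{key} shows that outside a set of such lines of mass $o(d)$ we have $\int_{-2k'}^{2k'}(Y'-1)_+\le\delta$. Then $Y(s)\ge s-\tau-\delta$ on $[\tau-k',\tau]$, and
$$
\int_{\tau-k'}^\tau f(Y(s))e^{-s}ds\ge e^{-2\delta}(1-e^{-\eta k'})e^{-\tau}.
$$
Let $\delta\to0$, $k'\to\infty$, and then $k\to\infty$. \qed

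\noindent\textbf{Proof of theorem \ref{gauss}:} Let $\Psi(\theta)=\EE M_\theta/d$, so that $\Psi'(\theta)=\EE\sum f(Y_i)/d$. We have $\lambda_i\le\varphi_0'(Y_i)+\theta(1+\eta)f(Y_i)$. By (\ref{moments}) and lemma \ref{compare},
$$
\liminf_{d\to\infty}\Psi'(\theta)\ge\frac1{1+\eps+\theta(1+\eta)}\qquad(\theta>0).
$$
On the other hand, the trial vector $v=-sx/T$ and lemma \ref{count} give
$$
\Psi(\theta)\le s+De^{-s}\int\varphi(t)e^{-t}dt+o(1)
$$
for every fixed $s$. Optimize in $s$, and put $c_\eps=\int\varphi_0(t)e^{-t}dt$. By Fatou's lemma and lemma \ref{apriori},
$$
-\eps K+\frac1{1+\eta}\log\frac{1+\eps+\theta(1+\eta)}{1+\eps}\le1+\log D+\log\big(c_\eps+\theta(1+7\eta)\big).
$$
Let $\eta\to0$, then $\theta\to\infty$, then $\eps\to0$. We get $1+\log D\ge0$. \qed

\section{Moving away from a constraint}
It remains to prove lemma \ref{key}. On any probability space carrying $x$, define a random index $I$ and a new probability measure $\PP^*$ by
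$$
\EE^*F_I=\EE\sum\lambda_iF_i\Big/\EE\sum\lambda_i ,
$$
where the weights $\lambda_i$ are always evaluated at $x$. Write $a=a_I$. We must show that $\EE^*\ip a{\nabla v(x)a}_+\to0$. By (\ref{moments}), $\EE^*(|X_I|+\lambda_I)\le C$, and events not involving $I$ which hold w.h.p. under $\PP$ do so under $\PP^*$.

There are two steps. We first show that $\ip a{\nabla v\,a}$ averages to almost zero over points $x-\ell a$ with $\ell$ large. We then show that it cannot be much larger at $x$ than at these points.

For a fixed $L\ge1$ write $x=z+g$, where $z\sim N(0,(T-L)\Id)$ and $g\sim N(0,L\,\Id)$ are independent under $\PP$.

\begin{lemma}\label{spread}
(i) Let $u_i$ be random vectors with $|u_i|\le1$, such that $g$ is $\PP$-independent of $(z,(u_i))$. Then $\EE^*|\ip{u_I}{g-La}|\le C\sqrt L$.

(ii) For each $\delta>0$ there is $\gamma>0$ such that for large $d$, every random matrix $0\preceq B\preceq\Id$ with $\EE\,\tr B\le\gamma d$ satisfies $\EE^*\ip a{Ba}\le\delta$.
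\end{lemma}
\textbf{Proof:} (i) Let $u_i^\perp$ be the component of $u_i$ orthogonal to $a_i$. Apply (\ref{test}) with $\xi_i=(|\ip{a_i}g-L|+|\ip{u_i^\perp}g|)/\sqrt L$. The function $\psi(s)=\EE\varphi(s+|\Gamma|)$, where $\Gamma\sim N(0,1)$, is admissible, and
$$
\EE\varphi(X_i+\xi_i)\le\sum_\pm\EE\psi\big(X_i\pm(\ip{a_i}g-L)/\sqrt L\big).
$$
The argument of $\psi$ has variance $T+b$ and mean $1/2-b/2-\beta_i$, where $b=1\pm2\sqrt L$. By lemma \ref{count}, the sum over $i$ is at most $Cd$, with $C$ independent of $L$.

(ii) Let $\mathcal C=\{i:\ip{a_i}z-\beta_i\ge-2L\}$. Then $\EE\#\mathcal C\le C_Ld$ by lemma \ref{count}, and $\PP^*(I\notin\mathcal C)\le C/\sqrt L$ by (i). Let $\Pi$ be the spectral projection of $\sum_{i\in\mathcal C}a_i\otimes a_i$ onto the eigenvalues greater than $\Lambda$. It depends only on $z$, and $\EE\,\tr\Pi\le C_Ld/\Lambda$. By (\ref{kkt}) and (\ref{moments}),
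$$
\EE\sum\lambda_i\ip{\Pi a_i}g=\EE\ip{x-\eps v}{\Pi g}\le L\,\EE\,\tr\Pi+C\sqrt L\,d .
$$
With (i), this gives $\EE^*|\Pi a|^2\le C_L/\Lambda+C/\sqrt L$. For $\Pi'=\Id-\Pi$ we have, pointwise, $\sum_{i\in\mathcal C}\ip{\Pi'a_i}{B\Pi'a_i}\le\Lambda\,\tr B$. Since $\PP^*(\lambda_I>L)\le C/L$,
$$
\EE^*\ip a{Ba}\le C/\sqrt L+C_L/\Lambda+3L\Lambda\gamma .
$$
Choose $L$, then $\Lambda$, then $\gamma$. Note that $B$ may depend on $x$ in any way. \qed

Let $g'$ be a copy of $g$ independent of $(z,g)$, and define
$$
x_\ell=x-\ell a,\qquad\ell^*=\ip{g-g'}a,\qquad x^*=x_{\ell^*}.
$$
By lemma \ref{spread}(i), $\EE^*|\ell^*-L|\le C\sqrt L$. We call a bounded random variable \emph{negligible} if its $L^1(\PP^*)$ norm tends to $0$ when $d\to\infty$ and then $L\to\infty$.

\begin{lemma}\label{far}
(i) If $B$ in lemma \ref{spread}(ii) is a function of $x$, the conclusion also holds for $B(x^*)$, with $\gamma$ independent of $L$.

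(ii) To each $x$ assign a finite set $\mathcal F(x)$ of vectors of norm at most $1/\eps$, with $\EE\#\mathcal F(x)\le C_1d$. The assignment may depend on $L$, but $C_1$ may not. Then $\max_{e\in\mathcal F(x^*)}|\ip ea|$ is negligible.

(iii) $\EE^*[\ip a{\nabla v(x^*)a}\mid I,z,g]$ is negligible.
\end{lemma}
\textbf{Proof:} Let $x'=z+g'$. We first show that for each $\delta>0$ there is $C_\delta$, independent of $L$, such that for every measurable set $\mathcal E$,
\begin{equation}\label{contig}
\PP^*((I,z,x^*)\in\mathcal E)\le\delta+C_\delta\,\PP^*((I,z,x')\in\mathcal E).
\end{equation}
Put $m_i=\EE[\lambda_i|z]$ and $\pi_i=\PP(|X_i|\le k\,|\,z)$. Outside an event of $\PP^*$-probability $C/k+\delta'C_k$, we have $|X_I|\le k$, $\lambda_I\le k$ and $m_I\ge\delta'\pi_I$. Under $\PP$, given $z$, the point $x-\ip{g-g'}{a_i}a_i$ is independent of $X_i$ and has the law of $x'$. So the rest of the left side of (\ref{contig}), multiplied by $\EE\sum\lambda_i$, is at most
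$$
\EE\sum k\pi_i1_{\{m_i\ge\delta'\pi_i\}}1_{\mathcal E}(i,z,x')\le\frac k{\delta'}\,\EE\sum\lambda_i1_{\mathcal E}(i,z,x').
$$
This proves (\ref{contig}). We may therefore replace $x^*$ by $x'$ in (i) and (ii), and (i) follows from lemma \ref{spread}(ii).

For (ii), fix $t>0$. Let $B$ be the projection onto the span of those $e\in\mathcal F(x')$ with $|\ip eg|\ge tL/2$. Since $g$ is independent of $x'$, Chebyshev's inequality gives $\EE\,\tr B\le CC_1d/(t^2L)$. So $|Ba|$ is negligible. Let $e_i\in\mathcal F(x')$ maximize $|\ip e{a_i}|$. By lemma \ref{spread}(i), $|\ip{e_I}{g-La}|\le tL/2$ outside an event of probability $C/(t\sqrt L)$. If in addition $|\ip{e_I}a|\ge t$, then $Be_I=e_I$, and so $|Ba|\ge\eps t$. This proves (ii).

The variable in (iii) is $\Theta(I,z,x^*)$, where $\Theta(I,z,x')$ is the average of $\ip a{\nabla v(x')a}$ over the coordinate $\ip{g'}a$. By (\ref{contig}) it suffices to bound $\Theta(I,z,x')$. Gaussian integration by parts in that coordinate, and the Cauchy--Schwarz inequality, give
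$$
\EE^*\Theta(I,z,x')^2\le\EE^*\ip a{\Sigma a},\qquad\Sigma=L^{-1}\mathrm{Cov}(v(x')\,|\,z).
$$
The Poincar\'e inequality gives $\Sigma\preceq\eps^{-2}\Id$, and (\ref{moments}) gives $\EE\,\tr\Sigma\le Cd/L$. Lemma \ref{spread}(ii) completes the proof. \qed

For the second step we replace $R^{-1}$ by a matrix which is almost monotone along the ray $x_\ell$. Fix $\delta>0$. For parameters $k>0$, $0<\zeta<1$ and a set of indices $J$, define the following functions of $x$:
$$
b_j=\min(1,e^{2(X_j+k)}),\qquad A_J=\eps\,\Id+\sum_jb_j\big(\zeta+\varphi''(Y_j)1_{j\notin J}\big)a_j\otimes a_j .
$$
Put $A=A_\emptyset$. Since $\theta>0$ we have $\varphi''\le C\varphi'$. By (\ref{moments}) and lemma \ref{count}, the expected trace norm of $A-R^{-1}$ is thus at most $(C/k+\zeta C_k)d$. The same holds for $A^{-1}-R$. Applying lemmas \ref{spread}(ii) and \ref{far}(i) to $\eps|A^{-1}-R|$, we fix $k$ and $\zeta$, independently of $L$, so that
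\begin{equation}\label{replace}
\EE^*|\ip a{(A^{-1}-R)a}|\le\delta\quad\text{both at $x$ and at $x^*$.}
\end{equation}

\begin{lemma}\label{mono}
For all $\Lambda,\sigma>0$ there is $m_0$ such that the following holds w.h.p. under $\PP^*$. Whenever $0\le\ell\le\ell'\le\Lambda$, we have $\sum_j(b_j(x_{\ell'})-2b_j(x_\ell))_+=o(1)$, and there is a set $J_0$ of at most $m_0$ indices such that
$$
A_{J\cup J_0}(x_{\ell'})\preceq(1+\sigma)A_J(x_\ell)\quad\text{for all }J.
$$
\end{lemma}
\textbf{Proof:} By (\ref{crude}), w.h.p. the indices with $X_j(x)<-\log^2d$ have total weight $\sum b_j=o(1)$ along the whole segment. For the other indices, lemma \ref{count}(ii) gives $\ip{a_j}a\ge-T^{-1/4}$, and hence $b_j(x_{\ell'})\le(1+o(1))b_j(x_\ell)$.

Write $\Delta$ for increments between $x_\ell$ and $x_{\ell'}$, and let $J_0=\{j:|\Delta\varphi''(Y_j)|>\sigma\zeta/2\}$. The matrix inequality now follows term by term, with $\eps\,\Id$ absorbing the weight $o(1)$. The function $\varphi''$ is nonnegative and Lipschitz. So $\Delta\lambda_j\Delta Y_j\ge0$ for all $j$, and $\Delta\lambda_j\Delta Y_j\ge c(\sigma,\zeta)>0$ for $j\in J_0$. But by (\ref{kkt}),
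$$
\sum\Delta\lambda_j\Delta Y_j=\ip{\Delta x-\eps\Delta v}{\Delta x+\Delta v}\le C\Lambda^2 .
$$
This bounds $\#J_0$. \qed

The exceptional set $J_0$ grows with $\Lambda$. The last lemma shows that it is nevertheless harmless.

\begin{lemma}\label{last}
The variable $\big(\ip a{A(x)^{-1}a}-\ip a{A(x^*)^{-1}a}\big)_+$ is negligible.
\end{lemma}
\textbf{Proof:} All probabilities here refer to $\PP^*$. Fix $0<\sigma<1$. Define
$$
Q(\ell,m)=\max_{\#J\le m}\ip a{A_J(x_\ell)^{-1}a}\in[0,1/\eps].
$$
Here and in the proof of lemma \ref{key} below, limits in $d$ are taken along a diagonal subsequence on which the countably many bounded expectations used in this proof converge (take $\sigma$ rational). Every sequence of dimensions has such a subsequence, which is all that lemma \ref{key} requires.

Choose integers $\ell_1,m_1\ge0$ for which $\lim_d\EE^*Q(\ell_1,m_1)$ is within $\sigma^2$ of its supremum over all such pairs. Put $Q_1=Q(\ell_1,m_1)$. Fix integers $\Lambda\ge\ell_1$ and $m$. For any $\sigma'>0$, lemma \ref{mono} provides $m'$ such that w.h.p. $(1+\sigma')Q(\Lambda,m')$ bounds both $Q_1$ and all $Q(\ell,m)$ with $\ell\le\Lambda$. By Markov's inequality, with probability at least $1-\sigma-o(1)$,
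\begin{equation}\label{saturate}
Q(\ell,m)\le Q_1+\sigma\quad\text{for all }0\le\ell\le\Lambda .
\end{equation}

Let $J_1$ attain $Q_1$, and let $u=A_{J_1}(x_{\ell_1})^{-1}a$, so that $\ip au=Q_1$. The numbers $b_j(x_{\ell_1})\ip{a_j}u^2$ have sum at most $1/(\eps\zeta)$. The limiting expectation of the sum of the $m$ largest is therefore bounded and increasing in $m$. Choose $m_2\ge1$ at which it is within $\sigma^2$ of its supremum, and let $W$ be the set of indices of the $m_2$ largest. For each fixed $m$, with probability at least $1-\sigma-o(1)$,
\begin{equation}\label{tail}
\sum_{j\in J\setminus W}b_j(x_{\ell_1})\ip{a_j}u^2\le\sigma\quad\text{whenever }\#J\le m .
\end{equation}
The numbers $\ell_1,m_1,m_2$ do not depend on $L$.

For large $L$ we have $\ell_1\le\ell^*\le2L$ with probability at least $1-\sigma$. From now on $A_J$ and $b_j$ are evaluated at $x^*$. Lemma \ref{mono} gives a constant $F_0=F_0(L)$ and a set $J_2$ with $\#J_2\le F_0$ and $\ip u{A_{J_2}u}\le(1+\sigma)Q_1$. Using (\ref{tail}) with $m=F_0$, we get
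\begin{equation}\label{almost}
\ip u{Au}\le Q_1+C\sigma+C\sum_{j\in W}b_j\ip{a_j}u^2 .
\end{equation}
We have to bound the last sum.

Let $F_t=(m_2+1)^tF_0$ and $r=\lceil m_2^2/(\eps\sigma)\rceil$. Let $q_{j,t}$ be the maximum of $\ip{a_j}{A_J^{-1}a_j}$ over $\#J\le F_t$, attained at $J(j,t)$, and let $e_{j,t}=A_{J(j,t)}^{-1}a_j$. The family
$$
\mathcal F=\{e_{j,t}:\ 0\le t<r,\ b_j\ge\sigma/m_2\}
$$
is a function of the point $x^*$ alone, and has at most $(rm_2/\sigma)\sum b_j$ elements. So lemma \ref{far}(ii) applies. For large $L$, with probability at least $1-\sigma$, we have $\ip ea^2\le\sigma/m_2$ for all $e\in\mathcal F$.

The sum $\sum_{j\in W}q_{j,t}$ increases with $t$ and is at most $m_2/\eps$. So for some $t<r$ we have $q_{j,t+1}-q_{j,t}\le\sigma/m_2$ for all $j\in W$. Put
$$
J_3=J_2\cup\bigcup_{j\in W}J(j,t),\qquad u'=A_{J_3}^{-1}a,
$$
and note that $\#J_3\le F_{t+1}$. For $j\in W$, the matrix $N_j=A_{J_3}^{-1}-A_{J(j,t)}^{-1}$ satisfies $0\preceq N_j\preceq\Id/\eps$ and $\ip{a_j}{N_ja_j}\le\sigma/m_2$. Hence $|N_ja_j|^2\le\sigma/(\eps m_2)$. Now $\ip{a_j}{u'}=\ip{e_{j,t}+N_ja_j}a$. Using just $|u'|\le1/\eps$ when $b_j<\sigma/m_2$, we obtain
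$$
\sum_{j\in W}b_j\ip{a_j}{u'}^2\le C\sigma .
$$
Moreover, by $A_{J_3}\preceq A_{J_2}$, and by (\ref{saturate}) with $m=F_r$ and $\Lambda=\lceil2L\rceil$,
\begin{align*}
\zeta\sum_jb_j\ip{a_j}{u-u'}^2&\le\ip{u-u'}{A_{J_3}(u-u')}\\
&=\ip u{A_{J_3}u}-2Q_1+\ip a{A_{J_3}^{-1}a}\le C\sigma .
\end{align*}
So (\ref{almost}) gives $\ip u{Au}\le Q_1+C\sigma/\zeta$. Consequently, with probability at least $1-4\sigma-o(1)$,
$$
\ip a{A^{-1}a}\ge2\ip au-\ip u{Au}\ge Q_1-C\sigma/\zeta\ge Q(0,0)-C'\sigma/\zeta .
$$
As $Q(0,0)=\ip a{A(x)^{-1}a}$ and $\sigma$ is arbitrary, the lemma follows. \qed

\noindent\textbf{Proof of lemma \ref{key}:} Let $\chi=\ip a{\nabla v(x)a}$ and $\chi^*=\ip a{\nabla v(x^*)a}$. Since $\chi$ is a function of $(I,z,g)$,
$$
\EE^*\chi_+\le\EE^*(\chi-\chi^*)_++\EE^*\big|\EE^*[\chi^*\mid I,z,g]\big| .
$$
Let $d\to\infty$ and then $L\to\infty$. By (\ref{kkt}), (\ref{replace}) and lemma \ref{last}, the first term is at most $4\delta$ in the limit. The second tends to $0$ by lemma \ref{far}(iii). Thus every sequence of dimensions has a subsequence along which $\limsup\EE^*\chi_+\le4\delta$, and $\delta$ was arbitrary. \qed

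This completes the proofs of theorems \ref{gauss}, \ref{main} and \ref{cover}.

\begin{remark}
We do not determine $C_n$ for any fixed $n\ge4$. It would also be interesting to know how fast the ratio between the volumes of random and of extremal ideal polytopes tends to $1$. The main obstacle to extracting a reasonable rate from our proof is the repeated pigeonholing in lemma \ref{last}.
\end{remark}

\end{document}
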